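# Kato's cohomological Hasse principle at the residue characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Kato's 1986 conjectures on the cohomological Hasse principle for regular proper schemes over finite fields, over rings of $p$-adic integers and over number rings, in every dimension and for all coefficients $\mathbb Z/m$. The part at the residue characteristics was open. We do not assume resolution of singularities. As a consequence, unramified class field theory of arithmetic schemes extends to all cohomological degrees.

## 1. Introduction

Schmidt's tame class field theory [Sc] rests on the Kato–Saito reciprocity isomorphism for regular proper arithmetic schemes. That isomorphism is the lowest-degree part of a system of conjectures of Kato [Ka].

Let $X$ be of finite type over a finite field, a number field, a completion of a number field, or the ring of integers of one of these. For $x\in X$ of characteristic $p$, put $\delta(x)=\operatorname{trdeg}(\kappa(x)/\mathbb F_p)$. For $x$ of characteristic $0$, let $\delta(x)$ be one plus the dimension of its closure in the generic fibre. Kato's complex $KC(X,\mathbb Z/m)$ has the term
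$$\bigoplus_{\delta(x)=a}H^{a+1}(\kappa(x),\mathbb Z/m(a))$$
in homological degree $a$, and its differentials are residue maps. In characteristic $p$, the symbol $\mathbb Z/p^r(a)$ means $W_r\Omega^a_{\log}[-a]$. Write $KH_a(X,\mathbb Z/m)$ for the homology of this complex.

**Theorem A.** *Let $m\ge1$ be any integer.*

1. *If $X$ is connected, smooth and proper over a finite field, then $KH_a(X,\mathbb Z/m)$ is $\mathbb Z/m$ for $a=0$ and vanishes for $a>0$.*
2. *If $X$ is regular, proper and flat over the ring of integers of a finite extension of $\mathbb Q_p$, then $KH_a(X,\mathbb Z/m)=0$ for all $a$.*
3. *Let $K$ be a number field and $B\subset\operatorname{Spec}\mathcal O_K$ a nonempty open subset. Let $X$ be connected, regular, proper and flat over $B$. The mapping fibre of*
$$KC(X,\mathbb Z/m)\to\bigoplus_{v\notin B}KC(X_{K_v},\mathbb Z/m),$$
*where the infinite places are included, has homology $\mathbb Z/m$ in degree $0$ and no other homology.*

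**Previous results.** Kato proved these statements in dimension two. Kerz and Saito [KS1] proved them when $m$ is invertible on the base. They use Gabber's prime-to-$\ell$ alterations, which are not available for $\ell=p$.

For $p\mid m$, statement (1) was known for projective $X$ in degrees $a\le4$ [JS2], and in all degrees assuming resolution of singularities [Ja, JS2]. In mixed characteristic, the results in arbitrary dimension concerned degrees $a\le3$ and required good or semistable reduction [JS1]. Jannsen [Ja] proved Kato's companion conjecture for varieties over number fields.

We deduce Theorem A from a computation of $p$-primary Kato homology for arbitrary schemes. For $X$ separated of finite type over $\mathbb Z_p$, let $X^{\rm an}$ be the space of pairs $(x,|\cdot|)$, where $x\in X$ and $|\cdot|$ is a non-archimedean absolute value on $\kappa(x)$ with $|\mathbb Z_p|\le1$ and $|p|<1$. Over $\mathbb F_p$ this is the Berkovich space for the trivial valuation. Over $\mathbb Q_p$ it is the product of the Berkovich space with an open interval. We write $^\vee$ for the Pontryagin dual.

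**Theorem B.** *For every separated $\mathbb Z_p$-scheme $X$ of finite type there are natural isomorphisms*
$$KH_a(X,\mathbb Z/p^r)\cong H^a_c(X^{\rm an},\mathbb Z/p^r)^\vee .$$

Regularity enters through the next theorem. For smooth schemes, and for the question in the regular case, compare [BEM, §9.2].

**Theorem C.** *If $X$ is a regular separated noetherian scheme of finite dimension, then $H^i_{\rm cdh}(X,\mathbb Z)=0$ for $i>0$.*

**Corollary D.**

1. *Let $X$ be regular and proper over $\mathbb Z$, and suppose that $m$ is odd or $X(\mathbb R)=\emptyset$. For all $a\ge0$ there is an isomorphism of finite groups*
$$CH_0(X,a;\mathbb Z/m)\cong H^{a+1}_{\text{ét}}(X,\mathbb Z/m)^\vee .$$
2. *If $V$ is a smooth proper variety with good reduction over a $p$-adic field, then $SK_1(V)/p^r\cong\pi_1^{\rm ab}(V)/p^r$.*

The case $a=0$ of (1) is unramified class field theory. Statement (2) is recorded as open for $\dim V>2$ in [Lü]. We do not treat $p$-torsion coefficients over local fields of characteristic $p$, or the variants over global function fields that involve such completions.

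**Method.** The comparison of Kato homology with a combinatorial theory by means of ample divisors and weights comes from [Ja, JS2, KS1]. The relation between weight zero and Berkovich spaces comes from [Be]; see also [KS2] for quotient singularities.

The main new step is Proposition 4.5. A Galois alteration produces a singular quotient $X'/G$. If $P$ is a curve with a free $G$-action, then $(X'\times P)/G$ is regular and has the same boundary combinatorics as $X'/G$. A hypersurface section of it gives an alteration that is split injective on top-degree combinatorial cohomology, even when its degree is divisible by $p$.

## 2. Valuation spaces and Theorem C

For a quasi-compact separated scheme $X$, let $X^\beth$ be the set of pairs $(x,|\cdot|)$, where $|\cdot|$ is a non-archimedean absolute value on $\kappa(x)$, possibly trivial, whose valuation ring has a centre on $X$ (cf. [Th]).

For $X=\operatorname{Spec}A$ this is the compact Hausdorff space of multiplicative non-archimedean seminorms $A\to[0,1]$. Closed subschemes and quasi-compact open subschemes both give closed subspaces. Gluing therefore makes every $X^\beth$ compact Hausdorff. We use Čech cohomology of compact pairs. It commutes with cofiltered limits and is invariant under relative homeomorphisms.

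**Lemma 2.1.** *For $X$ separated, noetherian and of finite dimension, and any abelian group $M$, there is a natural equivalence $R\Gamma_{\rm cdh}(X,M)\simeq R\Gamma(X^\beth,M)$.*

For varieties in characteristic zero, see [MV].

*Proof.* Consider $T\mapsto R\Gamma(T^\beth,M)$ on separated $X$-schemes of finite type.

An abstract blow-up square induces a relative homeomorphism of compact pairs, by the valuative criterion of properness. So does a Nisnevich square. Indeed, suppose that $T'\to T$ is étale and is an isomorphism over a closed subset. A point centred in that subset lifts uniquely, because the valuation ring of its completed residue field is henselian. Hence the functor satisfies cdh descent [Vo1].

Henselian valuation rings form a conservative family of cdh points [GK]. By continuity, it remains to show that $(\operatorname{Spec}R)^\beth$ is acyclic when $R$ is a valuation ring of finite rank.

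Let $\mathfrak p_0\subset\dots\subset\mathfrak p_t$ be the primes of $R$, and choose $a_j\in\mathfrak p_j\setminus\mathfrak p_{j-1}$. A point of $(\operatorname{Spec}R)^\beth$ is either the trivial absolute value on some $\kappa(\mathfrak p_j)$, or an absolute value with valuation ring $(R/\mathfrak p_{j-1})_{\mathfrak p_j}$. In the second case it is determined by $|a_j|\in(0,1)$. Thus $\sum_j|a_j|$ is a homeomorphism onto $[0,t]$. ∎

*Proof of Theorem C.* We use the following facts about homotopy $K$-theory, which we denote by $\mathbf{KH}$.

- The cdh site of $X$ has finite cohomological dimension [Vo1], and $\mathbf{KH}$ satisfies cdh descent [Ci].
- For a valuation ring $R$ one has $\mathbf{KH}_0(R)=\mathbb Z$ and $\mathbf{KH}_q(R)=0$ for $q<0$ [KeM].
- Since $X$ is regular, $\mathbf{KH}_{-i}(X)=K_{-i}(X)=0$ for $i>0$.

So $\mathbf{KH}$ is a connective cdh sheaf of spectra with $\pi_0=\mathbb Z$. Let $\mathbb S$ be the constant cdh sheaf on the sphere spectrum. The unit and the truncation give maps
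$$\mathbb S\to\mathbf{KH}\to H\mathbb Z$$
whose composite is the truncation of $\mathbb S$. It follows that the map
$$\pi_{-i}R\Gamma_{\rm cdh}(X,\mathbb S)\to H^i_{\rm cdh}(X,\mathbb Z)\tag{2.1}$$
is zero for every $i>0$.

Suppose the theorem fails, and let $i>0$ be maximal with $H^i_{\rm cdh}(X,\mathbb Z)\ne0$. Then $H^j_{\rm cdh}(X,M)=0$ for all $j>i$ and all finitely generated $M$. The obstructions to surjectivity of (2.1) lie in subquotients of the groups $H^{i+q+1}_{\rm cdh}(X,\pi_q\mathbb S)$ with $q\ge1$, and these groups vanish. So (2.1) is both zero and surjective, a contradiction. ∎

**Corollary 2.2.** *Let a finite group $G$ act on a connected regular quasi-projective $\mathbb Z_p$-scheme $T$. Then $(T/G)^\beth$ is $\mathbb Z/p^r$-acyclic.*

*Proof.* The space $T^\beth$ is acyclic by Theorem C and Lemma 2.1. The extensions of a valuation to a normal field extension are conjugate, so $(T/G)^\beth=T^\beth/G$. By Smith theory, the quotient of an $\mathbb F_p$-acyclic compact Hausdorff space by a finite group is $\mathbb F_p$-acyclic [Br, III.7]. ∎

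## 3. Two cohomology theories

In §§3–7, schemes are separated and of finite type over $S=\operatorname{Spec}\mathbb Z_p$. The closed and generic points of $S$ are $s$ and $\eta$. Coefficients are $\Lambda=\mathbb Z/p^r$ unless indicated otherwise.

The letter $k$ denotes $\mathbb F_p$ or $\mathbb Q_p$, and we put $\epsilon=0$ or $\epsilon=1$ respectively. For a $k$-variety $U$ put $\delta(U)=\dim U+\epsilon$ and $\bar U=U\otimes_k\bar k$.

Given $\pi:U\to S$, choose a compactification $X$ over $S$ with boundary $Y$. Let $W(U)$ and $E(U)$ be the total fibres of the square
$$\begin{array}{ccc}R\Gamma(X,\Lambda)&\to&R\Gamma(X_\eta,\Lambda)\\ \downarrow&&\downarrow\\ R\Gamma(Y,\Lambda)&\to&R\Gamma(Y_\eta,\Lambda)\end{array}$$
in cdh and étale cohomology respectively. We have $U^{\rm an}=X^\beth\setminus(Y^\beth\cup X_\eta^\beth)$. Lemma 2.1 and the definition of $R\pi_!$ give
$$W(U)=R\Gamma_c(U^{\rm an},\Lambda),\qquad E(U)=R\Gamma_s(S,R\pi_!\Lambda).$$
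In particular $E^{i+\epsilon}(U)=H^i_c(U_{\text{ét}},\Lambda)$ for a $k$-variety $U$.

Torsion étale cohomology satisfies cdh descent by proper base change. This gives a natural map
$$\gamma:W\to E .$$
Both theories are contravariant for proper maps, covariant for open immersions, and invariant under universal homeomorphisms. They have localization triangles, compatibly with $\gamma$.

Let $F$ be $W$, $E$ or $\operatorname{cone}(\gamma)$. For closed subsets $Y_j\subset X$, put $Y_I=\bigcap_{j\in I}Y_j$ and $Y_\emptyset=X$. There is then a Mayer–Vietoris spectral sequence
$$\bigoplus_{|I|=a}F^b(Y_I)\ \Rightarrow\ F^{a+b}\Big(X\setminus\bigcup Y_j\Big).\tag{3.1}$$

Put $F_i(U)=F^i(U)^\vee$. For a point $x$, put $F_i(x)=\varinjlim F_i(U)$, where $U$ runs over the dense open subsets of $\overline{\{x\}}$. The dual of $\gamma$ induces a map $\gamma_*$ from the niveau spectral sequence for $E$ to the one for $W$:
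$$\bigoplus_{\delta(x)=a}F_{a+b}(x)\ \Rightarrow\ F_{a+b}(X).\tag{3.2}$$
Cohomology with $\mathbb Z_p$-coefficients is the inverse limit over $r$, and $\mathbb Q_p$-coefficients are obtained by inverting $p$.

We use three known facts.

**(E1)** By local duality [Mi, II.1.8], the groups $E_i(X)$ are finite and are, up to reindexing, the étale homology groups of [JS1, JSS]. For $\delta(x)=a$ one has $E_{a+b}(x)=H^{a+1-b}(\kappa(x),\Lambda(a))$. The first differentials of (3.2) are Kato's residue maps up to sign [JSS]. Thus the row $b=0$ computes $KH_*(X,\Lambda)$.

**(E2)** For $d=\delta(x)$ and $r'\ge r$, the map $E_d(x,\mathbb Z/p^r)\to E_d(x,\mathbb Z/p^{r'})$ is injective. Indeed, the groups $H^d(\kappa(x),\mathbb Z/p^j(d))$ are generated by symbols [BK, Vo2], so the relevant connecting homomorphism vanishes.

**(E3)** Let $U$ be smooth and affine of pure dimension $n$ over $k$, and let $d=n+\epsilon$. Then $H^i_c(\bar U,\Lambda)=0$ for $i<n$. This also holds for $k=\mathbb F_p$; see [KS1, §1]. Hence
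$$E^d(U,\mathbb Z_p)=H^n_c(\bar U,\mathbb Z_p)^{\operatorname{Gal}(\bar k/k)},$$
and this is a free $\mathbb Z_p$-module of finite rank.

Call a $k$-variety *small* if it is integral, affine and étale over some $\mathbb A^n_k$. Small open subsets are cofinal in the definition of $F_i(x)$. The next proof adapts the inflation homotopy of [HL].

**Lemma 3.1.** *Let $U$ be small. Let $g:U_1\to U$ be proper and a universal homeomorphism over a dense open subset of $U$. Then $g^*:W^i(U)\to W^i(U_1)$ has a retraction, compatibly for all $r$.*

*Proof.* Write $U=\operatorname{Spec}A$ with
$$A=k[x_1,\dots,x_n,y_1,\dots,y_l]/(F_1,\dots,F_l)$$
and $\det(\partial F_i/\partial y_j)\in A^\times$. Points $u\in U^{\rm an}$ are seminorms on $A$, with the topology of pointwise convergence.

Let $\tau:A\to A[[z_1,\dots,z_n]]$ be the Taylor homomorphism, so that $\tau(x)=x+z$ and $\tau(y)=y+w(z)$. Write $\tau(a)=\sum a_\alpha z^\alpha$. Multiplying the equations $F(x+z,y+w)=0$ by the inverse Jacobian gives $w=\Phi(z,w)$. Here $\Phi$ is a vector of polynomials over $A$, and each of its monomials $z^\beta w^\nu$ satisfies $2|\beta|+|\nu|\ge2$.

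Let $R(u)$ be the maximum of $2$ and the absolute values at $u$ of the coefficients of $\Phi$. By induction on $|\alpha|$, the coefficient of $z^\alpha$ in $w$ has absolute value at most $R(u)^{2|\alpha|-1}$. So all $z_i$ and $w_j$ have Gauss norm less than $1$ at radius $R(u)^{-2}$.

For $t\in[0,1]$ define a multiplicative seminorm by
$$|a|_{h_t(u)}=\max_\alpha|a_\alpha|_u\,\big(tR(u)^{-3}\big)^{|\alpha|}.$$
The terms are $O(2^{-|\alpha|})$, locally uniformly in $u$, so $h$ is continuous. It preserves $|p|$ and $\max(1,|x_i|,|y_j|)$. Hence it is a proper homotopy with $h_0=\mathrm{id}$.

For each $x\in U$, the Taylor map $A\to\kappa(x)[[z]]$ is flat, hence injective. So $h_1$ takes values in points lying over the generic point of $U$. These points lie in an open set over which $g^{\rm an}$ is a homeomorphism. Therefore $h_1=g^{\rm an}\circ\sigma$ for a continuous map $\sigma:U^{\rm an}\to U_1^{\rm an}$, which is proper because $h_1$ is. The retraction is $\sigma^*$. ∎

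## 4. Alterations that split on $W$

### Good pairs

A *semistable pair* $(Z,D)$ consists of a regular equidimensional projective $S$-scheme $Z$ and a divisor $D=D_1\cup\dots\cup D_l$. Each $D_I$ must be regular of pure codimension $|I|$, though it may be empty or disconnected. We also require the following.

- If $k=\mathbb F_p$, then $Z$ is an $\mathbb F_p$-scheme.
- If $k=\mathbb Q_p$, then $Z$ is flat over $\mathcal O_L$ for a finite extension $L$ of $\mathbb Q_p(\zeta_p)$. Its closed fibre over $\mathcal O_L$ is reduced and is a union of some of the $D_j$.

A *good pair* is the quotient of a semistable pair by a free action, over $S$, of a finite group that preserves each $D_j$. For a good pair, $Z\setminus D$ is a smooth $k$-variety with $\delta(Z\setminus D)=\dim Z$.

The *strata* are the connected components of the $D_I$, including those of $Z$. A stratum is *vertical* if it is an $\mathbb F_p$-scheme, and *horizontal* otherwise. A horizontal stratum has a finite étale Galois cover that is strictly semistable over $\mathcal O_L$.

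Let $\Delta^a(Z,D)$ be the group of integer-valued functions on the set of vertical strata of codimension $a$. Alternating sums of restrictions make $\Delta^\bullet(Z,D)$ a complex, concentrated in degrees $\epsilon,\dots,\dim Z$.

**Lemma 4.1.** *Let a finite group $G$ act on a good pair $(Z,D)$, preserving each $D_j$ but not necessarily freely. Then, naturally,*
$$W^i((Z\setminus D)/G)=H^i(\Delta^\bullet(Z,D)^G\otimes\Lambda).$$

*Proof.* Apply (3.1) to the images of the $D_j$ in $Z/G$. Their intersections are universally homeomorphic to the schemes $D_I/G$. Each of these is a disjoint union of quotients $C/G_C$ of strata by their stabilizers.

If $C$ is vertical, then $W(C/G_C)=\Lambda$ in degree $0$, by Corollary 2.2. If $C$ is horizontal, that corollary applies to both $C$ and $C_\eta$, and so $W(C/G_C)=0$. ∎

**Lemma 4.2.** *Fix a projective embedding of a good pair $(Z,D)$. In every sufficiently large degree there is a hypersurface section $H$ transversal to all strata. Then $(H,D\cap H)$ is a good pair. For a vertical stratum $C$, the intersection $C\cap H$ is nonempty if $\dim C\ge1$, and connected if $\dim C\ge2$.*

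*Proof.* The vertical components of the locally closed sets $D_I\setminus\bigcup_{j\notin I}D_j$ are smooth over $\mathbb F_p$, and together they contain every closed point of $Z$. By [Po, Thm. 1.3], in every large degree some form over $\mathbb F_p$ is transversal to all of them. Any lift of this form to $\mathbb Z_p$ is transversal to the strata at all closed points, hence everywhere. The last assertion is the usual nonemptiness and connectedness of ample divisors. ∎

### Galois alterations and free actions

**Theorem 4.3** (de Jong, Gabber). *Let $U$ be an integral affine $k$-variety. There are a connected semistable pair $(X',Y')$, a finite group $G$ acting on it and preserving each $Y'_j$, and a proper map*
$$g:(X'\setminus Y')/G\to U$$
*that is a universal homeomorphism over a dense open subset of $U$.*

This is the equivariant alteration theorem [dJ, 5.9, 5.11, 5.13], with Gabber's refinement [Vi, 4.4]. See [Zh, §4] for the formulation with $G$-strict semistable pairs.

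To obtain the form above, apply that theorem to a projective closure of $U$ over $S$ and to its boundary, which is the support of a Cartier divisor. For $k=\mathbb Q_p$, first pass to a geometrically irreducible component over a finite Galois extension containing $\zeta_p$, with the action of its stabilizer. The theorem gives a projective Galois alteration $X'$ that is regular, and semistable if $k=\mathbb Q_p$. On it, the preimage $Y'$ of the boundary is a $G$-strict normal crossings divisor. Take the $Y'_j$ to be the $G$-orbits of its components.

**Lemma 4.4** (Godeaux–Serre construction, cf. [Se]). *Every finite group $G$ acts freely on some smooth projective curve $P/S$ with geometrically connected fibres.*

*Proof.* Assume $G\ne1$. The non-free locus in $\mathbb P(\mathbb F_p[G]^{\oplus2})$ has codimension at least two. By [Po, Thm. 1.2], successive hypersurface sections of the quotient cut out a smooth projective curve $C_0$ that avoids the image of this locus. The preimage of $C_0$ is a $G$-torsor over $C_0$. It is a complete intersection of ample divisors, so it is geometrically connected. Lift $C_0$ to a smooth projective curve over $\mathbb Z_p$. The étale torsor lifts uniquely. ∎

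**Proposition 4.5.** *Let $U$ be small and put $d=\delta(U)$. Then $W^e(U)=0$ unless $\epsilon\le e\le d$. For each $e$ in this range there are a good pair $(Z,D)$ of dimension $e$ and a proper map $f:V=Z\setminus D\to U$ such that*
$$f^*:W^e(U)\to W^e(V)$$
*is injective for all $r$. For $e=d$, this map has a retraction, compatibly for all $r$.*

*Proof.* Take $(X',Y')$ and $G$ from Theorem 4.3, and put
$$U_1=(X'\setminus Y')/G,\qquad\Delta^\bullet=\Delta^\bullet(X',Y')^G.$$
By Lemmas 3.1 and 4.1, $W^e(U)$ is a direct summand of $W^e(U_1)=H^e(\Delta^\bullet\otimes\Lambda)$. This proves the vanishing statement.

Take $P$ from Lemma 4.4 and form
$$(Z^{d+1},D^{d+1})=(X'\times_SP,\ Y'\times_SP)/G.$$
The diagonal action is free, so this is a good pair of dimension $d+1$. Its interior is proper over $U_1$. Since the fibres of $P$ are geometrically connected, the strata of $X'\times_SP$ correspond bijectively and equivariantly to those of $X'$. Hence
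$$\Delta^\bullet(Z^{d+1},D^{d+1})=\Delta^\bullet .$$

Use Lemma 4.2 repeatedly to cut this pair down to a good pair $(Z,D)$ of dimension $e$. A vertical stratum of codimension $a<e$ has dimension at least two before each cut, so it stays connected and nonempty. A vertical stratum of codimension $e$ stays nonempty. Horizontal strata give only horizontal strata. Therefore
$$\Delta^a\to\Delta^a(Z,D)$$
is bijective for $a<e$. For $a=e$ it is pullback of functions along a surjection of finite sets, so it is split injective. This gives injectivity on $H^e(-\otimes\Lambda)$.

If $e=d$, both complexes end in degree $d$. A retraction in degree $d$, together with the inverse maps in lower degrees, is then a retraction of complexes. ∎

## 5. A Lefschetz theorem with $p$-torsion coefficients

**Lemma 5.1.** *Let $(Z,D)$ be a good pair, and let $H$ be a transversal hypersurface section of sufficiently large degree. For every stratum $C$ one has $E^i(C\setminus H)=0$ for $i<\dim C$.*

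*Proof.* By dévissage we may take $\Lambda=\mathbb F_p$.

*Vertical strata.* Let $j:C\setminus H\to C$ be the inclusion. The Artin–Schreier sequence
$$0\to j_!\mathbb F_p\to\mathcal O_C(-H)\xrightarrow{F-1}\mathcal O_C(-H)\to0$$
is exact on the étale site. Serre duality and Serre vanishing give the result.

*Horizontal strata.* By the Hochschild–Serre spectral sequence, we may pass to a finite étale Galois cover. So assume that $C$ is strictly semistable over $\mathcal O_L$, of relative dimension $n$, with $\zeta_p\in L$. Let $Y$ be its closed fibre and put $Y_H=Y\cap H$. On either of these schemes, let $\omega^q$ be the locally free sheaf of logarithmic $q$-forms over the log point.

Consider a sheaf $\mathcal F$ defined on both $Y$ and $Y_H$, with a restriction map. Say that $\mathcal F$ has *level* $\ge t$ if the fibre of $R\Gamma(Y,\mathcal F)\to R\Gamma(Y_H,\mathcal F)$ lies in degrees $\ge t$.

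**Step 1: $\omega^q$ has level $\ge n-q$.** The scheme $Y$ is Cohen–Macaulay. So for $H$ of large degree,
$$H^a(Y,\omega^q_Y(-tH))=0\qquad(a<n,\ t\ge1,\ q\ge0).$$
Hence $\omega_Y^q(-tH)|_{Y_H}$ has no cohomology in degrees less than $n-1$. We have the exact sequences
$$0\to\omega^{q-1}_{Y_H}(-H)\to\omega^q_Y|_{Y_H}\to\omega^q_{Y_H}\to0 .$$
Twisting them and using induction on $q$ gives $H^a(Y_H,\omega^q_{Y_H}(-tH))=0$ for $a+q<n-1$ and $t\ge1$.

The kernel of the surjection $\omega^q_Y\to\omega^q_{Y_H}$ is an extension of $\omega^{q-1}_{Y_H}(-H)$ by $\omega^q_Y(-H)$. Its cohomology therefore lies in degrees $\ge n-q$.

**Step 2: cocycles, boundaries and logarithmic forms.** Let $\mathcal B^q\subset\mathcal Z^q\subset\omega^q$ be the sheaves of exact and closed forms. The differential and the logarithmic Cartier operator give exact sequences of étale sheaves
$$0\to\mathcal Z^{q-1}\to\omega^{q-1}\to\mathcal B^q\to0,\qquad 0\to\mathcal B^q\to\mathcal Z^q\to\omega^q\to0,$$
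$$0\to\omega^q_{\log}\to\mathcal Z^q\to\omega^q\to0 .$$
Starting from $\mathcal B^0=0$, induction shows that $\mathcal B^q$, $\mathcal Z^q$ and $\omega^q_{\log}$ have level $\ge n-q$. It follows that $\omega^{q-1}/\mathcal B^{q-1}$ also has level $\ge n-q$.

**Step 3: vanishing cycles.** Let $i$ and $j$ now be the inclusions of the closed and generic fibres, and put $M^q=i^*R^qj_*\mu_p^{\otimes q}$. By the theorem of Bloch–Kato and Hyodo ([Hy, 1.6]; see also [Sa, 3.3.7]), $M^q$ has a finite filtration whose graded pieces are among
$$\omega^q_{\log},\quad\omega^{q-1}_{\log},\quad\omega^{q-1}/\mathcal B^{q-1},\quad\omega^{q-1}/\mathcal Z^{q-1}\cong\mathcal B^q,\quad\omega^{q-2}/\mathcal Z^{q-2}\cong\mathcal B^{q-1}.$$
The filtration and these identifications are defined by symbols and a uniformizer of $L$. They therefore commute with restriction to $C\cap H$. So $M^q$ has level $\ge n-q$.

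Since $\zeta_p\in L$, we have $M^q\cong i^*R^qj_*\mathbb F_p$. Normality and proper base change give
$$E(C)=R\Gamma(Y,\tau_{\ge1}i^*Rj_*\mathbb F_p)[-1],$$
and the same formula holds for $C\cap H$. Thus the contribution of $M^q$ to $E(C\setminus H)$ lies in degrees $\ge(n-q)+q+1=\dim C$. ∎

**Proposition 5.2.** *Let $(Z,D)$ be a good pair of dimension $d$, put $V=Z\setminus D$, and take $H$ as in Lemma 5.1. Then $W^i(V\setminus H)=0$ for $i\ne d$, and $\gamma:W^d(V\setminus H)\to E^d(V\setminus H)$ is injective.*

*Proof.* Let $C$ be a stratum of dimension $c$. We compute $W(C\setminus H)$ using Corollary 2.2.

- If $C$ is horizontal, then $W(C)=W(C\cap H)=0$, so $W(C\setminus H)=0$.
- If $C$ is vertical and $c\ge2$, then $C\cap H$ is connected, so $W(C\setminus H)=0$.
- If $C$ is vertical and $c=1$, then $W(C\setminus H)$ is $H^0(C\cap H,\Lambda)/\Lambda$ in degree $1$. This group injects into $E^1(C\setminus H)$ by localization.
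- If $c=0$, then $W(C\setminus H)=\Lambda$ in degree $0$, and $\gamma$ is bijective in that degree.

In each case $W(C\setminus H)$ is concentrated in degree $c$, and $\gamma$ is injective in that degree. By Lemma 5.1, $\operatorname{cone}(\gamma)(C\setminus H)$ lies in degrees $\ge c$.

Now apply (3.1) to the subsets $D_j\setminus H$ of $Z\setminus H$. It shows that $W(V\setminus H)$ is concentrated in degree $d$, and that $\operatorname{cone}(\gamma)(V\setminus H)$ lies in degrees $\ge d$. ∎

## 6. The comparison with rational coefficients

The following is a form of Berkovich's weight-zero theorem [Be]. We include a proof for the $p$-adic coefficients needed here.

**Proposition 6.1.** *For every $k$-variety $V$, the groups $W^i(V,\Lambda)$ are finite, and $\gamma$ induces isomorphisms*
$$W^{i+\epsilon}(V,\mathbb Q_p)\cong H^i_c(\bar V,\mathbb Q_p)^{\operatorname{Gal}(\bar k/k)}.$$

*Proof.* Finiteness follows from Theorem 4.3, Lemma 4.1 and localization, by induction on the dimension.

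Define $T^i(V)$ as follows.

- For $k=\mathbb F_p$, it is the generalized $1$-eigenspace of Frobenius on $H^i_c(\bar V,\mathbb Q_p)$.
- For $k=\mathbb Q_p$, it is the generalized $1$-eigenspace of $\varphi$ on $(B_{\rm st}\otimes H^i_c(\bar V,\mathbb Q_p))^{\operatorname{Gal}(\bar k/k)}$.

In the second case the representations are potentially semistable [Ki], and $D_{\rm st}$ is exact on such representations. So in both cases $T^*$ has localization sequences. The space $T^i(V)$ contains the Galois invariants of $H^i_c(\bar V,\mathbb Q_p)$. It therefore suffices to prove that
$$W^{i+\epsilon}(V,\mathbb Q_p)\to T^i(V)\tag{6.1}$$
is bijective.

We use induction on $n=\dim V$. By localization and Theorem 4.3, we may assume $V=Z_k/G$. Here $Z$ underlies a connected semistable pair, and $Z_k$ is its fibre over $k$. On both sides of (6.1), the value on $Z_k/G$ is the $G$-invariant part of the value on $Z_k$. For $W$, this follows from Lemma 4.1. So we may assume $V=Z_k$.

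Suppose $k=\mathbb F_p$. The group $H^i(\bar Z,\mathbb Q_p)$ is the slope-zero part of crystalline cohomology, so it is pure of weight $i$ [KM]. Both sides of (6.1) vanish for $i>0$, and both are the constants for $i=0$.

Suppose $k=\mathbb Q_p$, and let $Y$ be the closed fibre of $Z$ over $\mathcal O_L$. By Shapiro's lemma and the semistable comparison theorem [Ts], $T^i(Z_k)$ is the generalized $1$-eigenspace of $\varphi$ on the Hyodo–Kato cohomology of $Y$.

In the weight spectral sequence [Mo], only the row of weight zero contributes to this eigenspace, by [KM]. That row is formed by the groups $H^0_{\rm crys}$ of the strata of $Y$. Its generalized $1$-eigenspace is $\Delta^{\bullet+1}(Z,Y)\otimes\mathbb Q_p$. So for $Z_k$, the two sides of (6.1) have the same dimension, and they vanish for $i>n$.

Choose $H$ for the pair $(Z,Y)$ as in Lemma 5.1, and put $V'=Z_k\setminus H$. The same dimension count applies to $H_k$. Thus the two sides of (6.1) for $V'$ have the same Euler characteristic, and $T^i(V')=0$ for $i>n$.

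By (E3) and Proposition 5.2, both sides for $V'$ are concentrated in the degree $i=n$, and (6.1) is injective in that degree. Hence (6.1) is bijective for $V'$. It is bijective for $H_k$ by induction, and therefore for $Z_k$. ∎

**Corollary 6.2.** *In the situation of Proposition 5.2, the map $W^d(V\setminus H,\mathbb Z_p)\to E^d(V\setminus H,\mathbb Z_p)$ is bijective.*

*Proof.* The variety $V\setminus H$ is smooth and affine. Both groups are free of finite rank, by Proposition 5.2 and (E3). Their ranks agree by Proposition 6.1. The composite
$$W^d(V\setminus H,\mathbb Z_p)/p\to E^d(V\setminus H,\mathbb Z_p)/p\to E^d(V\setminus H,\mathbb F_p)$$
is injective by Proposition 5.2. So the map is bijective modulo $p$, and hence bijective. ∎

## 7. Proof of Theorem B

**Proposition 7.1.** *Let $x$ be a point with $\delta(x)=d$. Then $W_e(x)=0$ for $e\ne d$, and $\gamma_*:E_d(x)\to W_d(x)$ is bijective.*

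*Proof.* Every class under consideration is represented on a small open subset $U$ of $\overline{\{x\}}$.

**Vanishing.** By Proposition 4.5 we need only consider $\epsilon\le e<d$. That proposition gives a proper map $f:V\to U$ with $\delta(V)=e$ such that $f_*:W_e(V)\to W_e(U)$ is surjective. Every class in $W_e(U)$ therefore vanishes on the dense open subset $U\setminus f(V)$.

For the remaining two steps, take $f:V=Z\setminus D\to U$ from Proposition 4.5 with $e=d$, and take $H$ as in Lemma 5.1. Put
$$U_2=U\setminus f(V\cap H),\qquad V_2=f^{-1}(U_2)\subset V\setminus H.$$
The open subset $U_2$ is dense, because $\delta(V\cap H)<d$.

**Surjectivity.** Let $c\in W_d(U)$. By Proposition 4.5, $c=f_*c'$ for some $c'\in W_d(V)$. By Proposition 5.2, $c'|_{V\setminus H}=\gamma_*\alpha$ for some $\alpha\in E_d(V\setminus H)$. Hence
$$c|_{U_2}=\gamma_*f_*(\alpha|_{V_2}).$$

**Injectivity.** We first prove that
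$$\operatorname{im}\big(E^d(U_2,\mathbb Z_p)\to E^d(U,\mathbb Z_p)\big)\subset\gamma\,W^d(U,\mathbb Z_p).\tag{7.1}$$

Let $\xi$ belong to the left side. By (E3) and Proposition 6.1, we have $p^t\xi=\gamma(w)$ for some $t\ge0$ and some $w\in W^d(U,\mathbb Z_p)$.

The class $f^*\xi$ comes from $E^d(V_2,\mathbb Z_p)$, and hence from $E^d(V\setminus H,\mathbb Z_p)$. By Corollary 6.2, $f^*\xi=\gamma(w')$ for some $w'\in W^d(V,\mathbb Z_p)$. Thus $\gamma(f^*w-p^tw')=0$. By Proposition 6.1, the element $f^*w-p^tw'$ is torsion.

Let $\rho$ be the retraction of $f^*$ given by Proposition 4.5. Applying $\rho$ shows that $w-p^t\rho(w')$ is torsion. Hence $\xi-\gamma\rho(w')$ is torsion. The group $E^d(U,\mathbb Z_p)$ is torsion-free by (E3), so $\xi=\gamma\rho(w')$. This proves (7.1).

Now take a class in the kernel of $E_d(x)\to W_d(x)$. We may choose $U$ so that the class is represented by some $\alpha\in E_d(U,\mathbb Z/p^r)$ with $\gamma_*\alpha=0$.

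View $\alpha$ as a character of $E^d(U,\mathbb Z_p)$. It vanishes on $\gamma W^d(U,\mathbb Z_p)$, so by (7.1) it vanishes on $E^d(U_2,\mathbb Z_p)$. The latter is an inverse limit of finite groups. Hence $\alpha$ maps to zero in $E_d(U_2,\mathbb Z/p^{r'})$ for some $r'\ge r$. By (E2), its class in $E_d(x,\mathbb Z/p^r)$ is zero. ∎

*Proof of Theorem B.* By Proposition 7.1, the spectral sequence (3.2) for $W$ is concentrated in the row $b=0$. Moreover $\gamma_*$ identifies that row with the corresponding row for $E$. By (E1),
$$KH_a(X,\Lambda)\cong W_a(X)=H^a_c(X^{\rm an},\Lambda)^\vee.\qquad∎$$

## 8. Proofs of Theorem A and Corollary D

*Proof of Theorem A(1) and A(2).* The prime-to-$p$ parts are the theorem of Kerz and Saito [KS1]. So let $m=p^r$, and assume that $X$ is connected. Since $X$ is proper over $\mathbb Z_p$,
$$W(X)=\operatorname{fib}\big(R\Gamma_{\rm cdh}(X,\Lambda)\to R\Gamma_{\rm cdh}(X_\eta,\Lambda)\big).$$
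In case (1) the generic fibre is empty, so Theorem C gives $W(X)=\Lambda$. In case (2) both $X$ and $X_\eta$ are regular and connected, so Theorem C gives $W(X)=0$. Now apply Theorem B. ∎

*Proof of Theorem A(3).* We omit the coefficients $\mathbb Z/m$. For a $K$-variety $V$, put
$$\Phi(V)=\operatorname{fib}\Big(KC(V)\to\bigoplus_{\text{all }v}KC(V_{K_v})\Big).$$
Jannsen [Ja, Thm. 0.5] shows that the restriction map lands in the direct sum. He also shows that, for $V$ connected, smooth and projective, $\Phi(V)$ has homology $\mathbb Z/m$ in degree $0$ and no other homology.

This extends to smooth proper $V$ by induction on the dimension. By Chow's lemma and Hironaka's theorem, a sequence of blow-ups in smooth connected centres makes $V$ projective. At each step, the map from the exceptional divisor to the centre induces a quasi-isomorphism on $\Phi$, by induction. By localization, so does the blow-up itself.

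Let $X_v$ be the fibre of $X$ at a closed point $v\in B$, and let $\mathcal O_v$ be the completed local ring. Restriction maps the exact sequence
$$0\to\bigoplus_{v\in B}KC(X_v)\to KC(X)\to KC(X_K)\to0$$
to the direct sum over $v\in B$ of the exact sequences
$$0\to KC(X_v)\to KC(X_{\mathcal O_v})\to KC(X_{K_v})\to0,$$
and it is the identity on the left-hand terms.

Each $X_{\mathcal O_v}$ is regular, so $KC(X_{\mathcal O_v})$ is acyclic by (2). Therefore $KC(X)$ is quasi-isomorphic to the fibre of $KC(X_K)\to\bigoplus_{v\in B}KC(X_{K_v})$. The mapping fibre in (3) is thus quasi-isomorphic to $\Phi(X_K)$. ∎

*Proof of Corollary D.* (1) Consider Bloch's complex of zero-cycles modulo $m$. Its Zariski and étale hypercohomology both satisfy localization. The étale version is dual to the étale cohomology of $\mathbb Z/m$ [Ge].

Under our hypothesis, every $\kappa(x)$ has cohomological dimension at most $\delta(x)+1$ at the primes dividing $m$. By the Beilinson–Lichtenbaum theorem for fields, the two niveau spectral sequences differ only in the row formed by the Kato complex. This gives the standard exact sequence (cf. [JS2, KS1])
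$$KH_{a+2}(X,\mathbb Z/m)\to CH_0(X,a;\mathbb Z/m)\to H^{a+1}_{\text{ét}}(X,\mathbb Z/m)^\vee\to KH_{a+1}(X,\mathbb Z/m).$$
The hypothesis also makes the archimedean terms in Theorem A(3) vanish. So the outer groups are zero by Theorem A. The étale cohomology groups are finite, by the finiteness theorem for proper maps and [Mi, II.3].

(2) The low-degree terms of (3.2) for $E$, together with the Merkurjev–Suslin theorem, give an exact sequence (cf. [JS1])
$$KH_3(V,\mathbb Z/p^r)\to SK_1(V)/p^r\to\pi_1^{\rm ab}(V)/p^r\to KH_2(V,\mathbb Z/p^r).$$
Let $X$ be a smooth proper model of $V$, with closed fibre $Y$. By Theorem A(2) and localization, $KH_a(V,\mathbb Z/p^r)\cong KH_{a-1}(Y,\mathbb Z/p^r)$. This group vanishes for $a\ge2$ by Theorem A(1). ∎
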